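\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Hm}{\mathcal H}
\newcommand{\Pm}{\mathcal P}
\newcommand{\Li}{\mathcal L}
\newcommand{\Sph}{\mathbf S}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\exc}{\mathbf{exc}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator*{\avg}{avg}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Singular sets in anisotropic mean curvature flow]{The dimension of singular sets in generic anisotropic mean curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

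\begin{document}

\begin{abstract}
For motion by anisotropic mean curvature in $\R^n$, we prove that almost every level set of the level set flow is smooth outside a closed set of parabolic Hausdorff dimension at most $n-1$. At almost every time the singular set thus has dimension at most $n-3$. No curvature condition on the initial data and no symmetry of the anisotropy are assumed.
\end{abstract}

\maketitle

\section{Introduction}

Motion by anisotropic mean curvature can be continued past singularities by the level set method \cite{CGG} or by minimizing movements \cite{ATW}. A basic question is how large the singular sets of these weak solutions can be. We show that, for arbitrary smooth initial data and in every dimension, almost every level set is singular only in codimension two; see Theorem \ref{thm main}.

For the area functional, almost every level set is a unit density Brakke flow \cite{ES4,Ilm}, and is therefore smooth almost everywhere \cite{Bra,KT}. Optimal dimension bounds are available for mean convex flows \cite{Whi} and for surfaces in $\R^3$ \cite{BK}. These results depend on monotonicity formulas, which are peculiar to the area \cite{All74}. The anisotropic theory has mainly addressed existence, uniqueness and approximation; see \cite{CMNP,CN} and the recent \cite{ADMS}. We know of no published dimension bound for singular sets of anisotropic flows when $n\ge3$.

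For minimizers of anisotropic energies there is a substitute for monotonicity, due to Schoen, Simon and Almgren \cite{SSA}, which shows that singular sets are $\Hm^{n-3}$-negligible. Our starting point is the form given to this argument by De Philippis and Maggi \cite{DPM} in their work on free boundaries. One bounds the second fundamental form in $L^2$ along an approximating sequence on which second variations make sense, shows by compactness that a point is regular if the rescaled curvature integrals are small, and concludes by a covering argument. This scheme was recently applied to Alt--Caffarelli problems in \cite{DNY}. Here we apply it to an evolution problem, where the surfaces are neither minimizing nor stable and several sheets may collapse onto each other.

The exponent we obtain is the parabolic counterpart of the exponent $n-3$ in \cite{SSA,DPM}. We do not know whether it can be lowered. We do not prove that the singular set is negligible in the critical dimension, and we say nothing about the exceptional levels.

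Let us fix the class of flows and the notion of regular point.

\begin{definition}[Anisotropic flows]\label{def flow}
Let $\Phi,\psi$ be positively one-homogeneous functions on $\R^n$, $n\ge2$, which are smooth and positive away from the origin. We assume that $\Phi$ is \emph{elliptic}, that is, $\nabla^2\Phi(\nu)$ is positive definite on $\nu^\perp$ for every $\nu\ne0$. Neither function needs to be even. If $M=\pa E$ is a smooth boundary with outer unit normal $\nu$ and second fundamental form $A=\nabla^M\nu$, we set $H=\tr(\nabla^2\Phi(\nu)A)$. A \emph{smooth flow} in an open set is a smooth family of properly embedded boundaries $M_t=\pa E_t$ with normal velocity
\begin{equation}\label{flow}
V=-\psi(\nu)\,H\,.
\end{equation}
We denote by $M$ its space-time track, and by $\iint_M$ the integral with respect to $d\Hm^{n-1}dt$.
\end{definition}

The level set equation associated with \eqref{flow} is
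\begin{equation}\label{lse}
\pa_tu=\psi(\nabla u)\,\Div\big(\nabla\Phi(\nabla u)\big)\,.
\end{equation}
If $u$ is a smooth solution with $\nabla u\ne0$, then each of the sets $\{u<s\}$ is bounded by a smooth flow. If $u_0$ is continuous and constant outside a compact set, then \eqref{lse} has a unique bounded, uniformly continuous viscosity solution $u$ with initial datum $u_0$. Moreover, $\vartheta\circ u$ is the solution with datum $\vartheta\circ u_0$ whenever $\vartheta$ is continuous and nondecreasing; see \cite{CGG,Gig}.

\begin{definition}[Regular and singular sets]
A point of $\{u=s\}\cap\{t>0\}$ is \emph{regular} if, in a space-time neighborhood of it, $\{u=s\}$ is the track of a smooth flow with $\{u<s\}$ on its inner side and $\{u>s\}$ on its outer side. We write $R^s$ for the set of regular points, $\Sigma^s$ for its complement in $\{u=s\}\cap\{t>0\}$, and $\Sigma^s_t=\{x:(x,t)\in\Sigma^s\}$.
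\end{definition}

The set $\Sigma^s$ is closed in $\R^n\times(0,\infty)$. We measure it by the Hausdorff measures $\Pm^d$ of the distance $\max\{|x-x'|,|t-t'|^{1/2}\}$, whose balls are $Q_r(x,t)=B_r(x)\times(t-r^2,t+r^2)$. The track of a smooth flow has dimension $n+1$ for this distance.

\begin{theorem}\label{thm main}
Let $u$ be the viscosity solution of \eqref{lse} with a datum $u_0\in C^\infty(\R^n)$ which is constant outside a compact set. Then, for almost every $s\in\R$,
\[
\Pm^{n-1+\gamma}(\Sigma^s)=0\qquad\forall\gamma>0\,,
\]
and $\iint_{R^s\cap\{t<T\}}|A|^p<\infty$ for every $p\in[1,2)$ and $T<\infty$.
\end{theorem}

\begin{remark}
Slicing a covering of $\Sigma^s$, we see that $\Sigma_t^s$ has Hausdorff dimension at most $n-3$ for almost every $t$ if $n\ge3$, and is empty for almost every $t$ if $n=2$. Taking $u_0$ equal to the signed distance near a given closed hypersurface, we obtain these conclusions for the flow of almost every nearby parallel hypersurface.
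\end{remark}

\begin{remark}\label{rmk prepared}
By Sard's theorem it suffices to consider levels in a bounded open interval $J$ whose closure consists of regular values of $u_0$. Let $\vartheta$ be smooth, with $\vartheta'>0$ in $J$, $\vartheta'=0$ elsewhere, and $\vartheta'$ first increasing and then decreasing in $J$. Since $\{u=s\}=\{\vartheta\circ u=\vartheta(s)\}$ for $s\in J$, we may replace $u_0$ by $\vartheta\circ u_0$. We call a datum of this form \emph{prepared}.
\end{remark}

The theorem follows from two propositions. The first one is a curvature estimate for smooth approximations in one more dimension. For a smooth solution $U$ of \eqref{lse} with $\nabla U\neq0$, the symbols $\nu$, $A$, $H$ refer at each point to the level set through that point.

\begin{proposition}\label{prop estimate}
Let $u_0$ be prepared, let $N=n+1$, and regard $u$ as a function on $\R^N\times[0,\infty)$ independent of $x_N$. There are extensions of $\Phi,\psi$ to $\R^N$ as in Definition \ref{def flow}, and smooth solutions $U_j$ of \eqref{lse} in $\R^N\times[0,\infty)$, such that
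\begin{equation}\label{approx}
\nabla U_j\neq0\,,\qquad |\nabla U_j|+|\pa_tU_j|\le C\,,\qquad U_j\to u\ \text{ locally uniformly}\,,
\end{equation}
and such that, for every $p\in(1,2)$ and every bounded open set $O\subset\R^N\times(0,\infty)$,
\begin{equation}\label{main estimate}
\sup_j\int_O\big(|A|^p\,|\nabla U_j|+|H|\big)\,dx\,dt<\infty\,.
\end{equation}
\end{proposition}

The second one is a regularity criterion, in which the level $s$ is weighed together with its neighbors. Given $\gamma\in(0,1)$ we set
\[
p=2-\frac\gamma2\,,\qquad\beta=\frac\gamma{16}\,,\qquad M_j^s=\{U_j=s\}\,,
\]
and define measures $\sigma_j$ and $\mu_j$ on $O$, depending on $s$, by
\begin{equation}\label{def mu}
\begin{split}
\int\varphi\,d\sigma_j&=\iint_{M_j^s}\varphi+\int_{s-1}^{s+1}|s'-s|^{\beta-1}\Big(\iint_{M_j^{s'}}\varphi\Big)\,ds'\,,\\
\mu_j&=\Big(1+|A|^p+\frac{|H|}{|\nabla U_j|}\Big)\,\sigma_j\,.
\end{split}
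\end{equation}

\begin{proposition}\label{prop criterion}
Let $N\ge3$, and let $U_j$ be smooth solutions of \eqref{lse} in an open set $O\subset\R^N\times(0,\infty)$ which satisfy \eqref{approx}. Assume that $s$ is not the value of $u$ at a local maximum or minimum point, and that $\mu_j$ converges weakly-$*$ to a Radon measure $\mu$. If $X\in\{u=s\}\cap O$ and
\begin{equation}\label{good point}
\limsup_{r\to0^+}\frac{\mu(Q_r(X))}{r^{N-1+\gamma}}<\infty\,,
\end{equation}
then $X$ is regular, and a subsequence of $M_j^s$ converges smoothly to $\{u=s\}$ near $X$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm main}]
We may assume that $u_0$ is prepared. Fix $\gamma\in(0,1)$ and $T>0$, and let $O=B\times(-1,1)\times(0,T)$, where $B\subset\R^n$ is an open ball containing $\spt\nabla u_0$. By comparison with half-spaces, $u$ is constant outside $B$. By \eqref{approx}, \eqref{main estimate}, the coarea formula and Fubini's theorem, the integral of $\mu_j(O)$ with respect to $s\in\R$ is bounded uniformly in $j$. By Fatou's lemma, for almost every $s$ a subsequence of $\mu_j$ converges to a finite measure $\mu$. We also discard the local extreme values of $u$, which are at most countably many.

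By Vitali's covering lemma, \eqref{good point} holds outside a $\Pm^{N-1+\gamma}$-null set. Hence, by Proposition \ref{prop criterion}, the product of $\Sigma^s\cap\{t<T\}$ with an interval is $\Pm^{n+\gamma}$-null. Slicing with respect to $x_N$ gives $\Pm^{n-1+\gamma}(\Sigma^s\cap\{t<T\})=0$. Moreover, almost every regular point satisfies \eqref{good point}, and near such a point the smooth convergence shows that $|A|^p\,d\Hm^{N-1}dt\le\mu$. This gives the integrability of $|A|^p$. We conclude by letting $\gamma\to0$ and $T\to\infty$ along a sequence.
\end{proof}

Both propositions are proved in section \ref{section proofs}. The appendix contains two variation formulas and the construction of the functions $U_j$.

We end with a few words on the two proofs. In Proposition \ref{prop estimate}, the foliation by level sets plays the role that stability has in \cite{DPM}, at the price of an arbitrarily small loss in the exponent. The bound on $\int|H|\,dx$ is the anisotropic version of an estimate of Evans and Spruck \cite{ES4}. In Proposition \ref{prop criterion}, small curvature forces the blow-ups at $X$ to lie in hyperplanes, and the difficulty is to exclude multiple sheets. Between two sheets $U_j-s$ has a ridge or a valley. If this is low at scale $r$, it carries a definite amount of $\int|H|\,dx$ on levels very close to $s$, against \eqref{good point}. If it is higher than $r^{2-\gamma/2}$, it cannot disappear at smaller scales. Indeed, its height changes in time by $O(r^2)$, and it changes in space only across lines tangent to a nearby level set, which are few because curvature is small. This is incompatible with the Lipschitz bound on $U_j$.

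\section{Proofs}\label{section proofs}

Throughout this section we work in $\R^N$, $N\ge3$. Constants may depend on $N$, $\Phi$ and $\psi$, integrals on hypersurfaces are taken with respect to $\Hm^{N-1}$, and $\avg$ denotes an average. Let $\Gamma=c_1\Phi+\ell$, with $c_1\in\R$ and $\ell$ linear. By Lemma \ref{lemma variations}, every smooth flow satisfies
\begin{align}
c_1\int_{M_t}H\,Y\cdot\nu&=\int_{M_t}\Gamma(\nu)\Div Y-\nu\cdot\nabla Y[\nabla\Gamma(\nu)]\,,\label{var space}\\
\frac d{dt}\int_{M_t}g\,\Gamma(\nu)&=-\int_{M_t}\psi(\nu)H\,\big(c_1gH+\nabla g\cdot\nabla\Gamma(\nu)\big)\,,\label{var time}
\end{align}
for vector fields $Y(x)$ and functions $g(x)$ of class $C^1$ with compact support on $M_t$.

\begin{proof}[Proof of Proposition \ref{prop estimate}]
Let $U=u_\e-\e x_N$ be the solutions given by Lemma \ref{lemma regularization}. They satisfy \eqref{approx} along any sequence $\e_j\to0$. The derivatives of $U$ are periodic in $(x_1,\dots,x_n)$ and independent of $x_N$. In this proof we integrate over a period cell in $\R^n$, so that divergences have zero integral. Set
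\[
F=\Phi(\nabla U)\,,\qquad z=\nabla\Phi(\nabla U)\,.
\]
Then $H=\Div z$, $\pa_tU=\psi(\nabla U)H$, $z\cdot\nabla U=F$ and $\nabla F=\nabla^2U[z]$. Since $\frac d{dt}\int F=-\int\psi(\nabla U)H^2$, we have
\begin{equation}\label{dissipation}
\int_0^\infty\!\!\int F\,H^2\le C\,.
\end{equation}

\medskip\noindent{\it Step one}: We bound $\int|H|$. We have $\pa_tH=\Div(\nabla^2\Phi(\nabla U)[\nabla\pa_tU])$, and thus $\int S(\pa_tU)\,\pa_tH\le0$ for every smooth nondecreasing $S$. Since $H$ and $\pa_tU$ have the same sign, letting $S$ tend to the sign function shows that $\int|H|$ is nonincreasing in time. Write $u_0=\vartheta\circ v$ as in Remark \ref{rmk prepared}. At $t=0$ we have $\nabla U=(\vartheta'(v)\nabla v,-\e)$. Since $\nabla^2\Phi(q)[q]=0$, $|\nabla^2\Phi(q)|\le C/|q|$, and $|\nabla v|\ge c$ on $\{v\in J\}$, we get
\[
|H|\le C+C\,\frac{\e^2\,|\vartheta''(v)|}{(\vartheta'(v)^2+\e^2)^{3/2}}\qquad\text{at }t=0\,.
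\]
As $\vartheta''$ changes sign only once, the coarea formula bounds the integral of the right-hand side independently of $\e$.

\medskip\noindent{\it Step two}: We bound the curvature. Let $\alpha=2/p-1>0$ and $K^2=|A|^2+|\nabla^M\log F|^2$, where $\nabla^M$ is the gradient along level sets. We multiply the identity
\[
\Div\big(Hz-\nabla z[z]\big)=H^2-\tr\big((\nabla z)^2\big)
\]
by $F^{1+\alpha}$ and integrate. Since $\nabla z[z]=\nabla^2\Phi(\nabla U)[\nabla F]$ and $\tr((\nabla z)^2)=\tr((\nabla^2\Phi(\nu)A)^2)\ge c|A|^2$, we find
\begin{equation}\label{bochner}
\begin{split}
(1+\alpha)\int F^\alpha H\,z\cdot\nabla F
&=\int(1+\alpha)F^\alpha\,\nabla^2\Phi(\nabla U)[\nabla F]\cdot\nabla F+F^{1+\alpha}\big(\tr((\nabla z)^2)-H^2\big)\\
&\ge\int F^{1+\alpha}(cK^2-H^2)\,.
\end{split}
\end{equation}
Up to errors that can be absorbed, the left-hand side is a time derivative. To see this, write
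\[
\nabla^2U=\frac{z\cdot\nabla F}{F^2}\,\nabla U\otimes\nabla U+R\,.
\]
For $\tau,\tau'\in\nu^\perp$ we have $R[z]\cdot z=0$, $R[z]\cdot\tau=\nabla F\cdot\tau$ and $R[\tau]\cdot\tau'=|\nabla U|A[\tau]\cdot\tau'$. As $z\cdot\nu\ge c$, it follows that $|R|\le CFK$. The function $G=\Phi^{2+\alpha}/\psi$ is $(1+\alpha)$-homogeneous, so that $\nabla^2G(q)[q]\cdot q=\alpha(1+\alpha)G(q)$. Therefore
\[
\begin{split}
\frac d{dt}\int G(\nabla U)&=-\int\psi(\nabla U)H\,\tr\big(\nabla^2G(\nabla U)\nabla^2U\big)\\
&\le-\alpha(1+\alpha)\int F^\alpha H\,z\cdot\nabla F+C\int F^{1+\alpha}|H|K\\
&\le-\frac{c\,\alpha}2\int F^{1+\alpha}K^2+C(\alpha)\int F^{1+\alpha}H^2\,,
\end{split}
\]
by \eqref{bochner} and Young's inequality. Since $F$ is bounded, \eqref{dissipation} gives $\int_0^\infty\!\int F^{1+\alpha}|A|^2\le C(\alpha)$. Finally, $F|A|^p=(F^{1+\alpha}|A|^2)^{p/2}\le1+F^{1+\alpha}|A|^2$, and \eqref{main estimate} follows.
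\end{proof}

The proof of Proposition \ref{prop criterion} requires some preparation. Our first lemma is a lower density estimate when $\ell=0$, and a local maximum principle in general. Its proof is a contact set argument of Aleksandrov--Bakelman--Pucci type, in the spirit of \cite{Cab,Sav,Wan}.

\begin{lemma}\label{lemma contact}
For every $\kappa\in(0,1/16]$ there is $c(\kappa)>0$ with the following property. If $M$ is a smooth flow in $B_1\times(-1,0]$ with $0\in M_0$, and $\ell$ is a linear function on $\R^N$ with $\ell\le1/8$ on $M$, then
\[
\iint_{M\cap\{\ell\ge-\kappa\}}1\ge c(\kappa)\,.
\]
\end{lemma}

\begin{proof}
Let $|y|^2<\kappa/2<h<\kappa$, and set $F_y(x,t)=|x-y|^2-t-\ell(x)$. Then $F_y(0,0)<h$, while $F_y>h$ at the points of $M$ with $|x|\ge9/10$ or $t\le-1/2$. Hence there is a first time $t$ at which $\min_{M_t}F_y=h$. Let $x$ be a minimum point. Then $\ell(x)\ge-\kappa$, and $\nabla F_y=-2d\,\nu$ at $(x,t)$ for some $d\in\R$, that is,
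\begin{equation}\label{contact map}
y=x-\tfrac12\nabla\ell+d\,\nu(x,t)\,,\qquad h=F_y(x,t)\,.
\end{equation}
Let $a=\psi(\nu)\nabla^2\Phi(\nu)$, so that $V=-\tr(aA)$. The Hessian of $F_y$ on $M_t$ at $x$ is $2(\mathrm{Id}+dA)\ge0$. The derivative of $F_y$ along the normal motion is $\dot F=-1+2d\tr(aA)\le0$. Since
\[
2\tr\big(a(\mathrm{Id}+dA)\big)-\dot F=1+2\tr a\,,
\]
both $|\mathrm{Id}+dA|$ and $|\dot F|$ are bounded by a constant. The map $(x,t,d)\mapsto(y,h)$ defined by \eqref{contact map} has Jacobian $|\det(\mathrm{Id}+dA)|\,|\dot F|$ with respect to $d\Hm^{N-1}dt\,dd$. Moreover, for each $(x,t)$ the condition $|y|<1$ confines $d$ to an interval of length two. Since every $(y,h)$ as above is attained, the area formula concludes the proof.
\end{proof}

We next need an a priori estimate for flat smooth flows with a single sheet. For the area this is contained in Brakke's theorem \cite{Bra,KT}. For $e\in\Sph^{N-1}$ let
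\[
\Psi_e(\nu)=\Phi(\nu)-\nabla\Phi(e)\cdot\nu\,.
\]
By ellipticity, $\Psi_e(\nu)$ is comparable to $|\nu-e|^2$ on $\Sph^{N-1}$, and $|\nabla\Psi_e(\nu)|\le C|\nu-e|$. We say that a smooth flow is \emph{$(e,\de)$-flat at scale $r$} if
\[
B_r\cap\{x\cdot e<-\de r\}\subset B_r\cap E_t\subset\{x\cdot e\le\de r\}\qquad\forall t\in(-r^2,0]\,.
\]
We fix a radial function $\zeta\in C_c^\infty(B_{1/2};[0,1])$ with $\zeta=1$ on $B_{1/4}$, and set
\[
\exc(r,e)=\frac1{r^{N+1}}\int_{-r^2}^0\int_{M_t\cap B_r}|\nu-e|^2\,,\qquad
W(r,e)=\sup_{-r^2/4\le t\le0}\frac1{r^{N-1}}\int_{M_t}\zeta\Big(\frac xr\Big)\Psi_e(\nu)\,.
\]

\begin{lemma}\label{lemma step}
There are $\theta\in(0,1/4)$, $\e_1>0$ and $C$ with the following property. Let $M$ be a smooth flow in $B_1\times(-1,0]$ with $0\in M_0$, which is $(e,\de)$-flat at scale $1$, and let $\de+\exc(1,e)\le\e_1$. Then $W(1,e)\le C\,\exc(1,e)$, and there is a unit vector $e'$ with $|e'-e|\le C\de$ such that $M$ is $(e',\de/2)$-flat at scale $\theta$ and
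\begin{equation}\label{W step}
W(\theta,e')\le W(1,e)+C\de\,,\qquad\exc(\theta,e')\le C\,\big(W(1,e)+\de\big)\,.
\end{equation}
\end{lemma}

\begin{proof}
We use orthonormal coordinates $x=(x',x_N)$ with $e=e_N$, write $\nu=(\nu',\nu_N)$, and denote by $D_r$ the discs of $\R^{N-1}$.

\medskip\noindent{\it Step one}: Energy estimates. By \eqref{var time} with $\Gamma=\Psi_e$ and $g=\eta^2$,
\[
\frac d{dt}\int_{M_t}\eta^2\Psi_e(\nu)+c\int_{M_t}\eta^2H^2\le C\int_{M_t}|\nabla\eta|^2|\nu-e|^2\,.
\]
Integrating from a suitable initial time we obtain
\begin{equation}\label{energy}
\sup_{-3/4\le t\le0}\int_{M_t\cap B_{9/10}}|\nu-e|^2+\int_{-3/4}^0\int_{M_t\cap B_{9/10}}H^2\le C\,\exc(1,e)\,.
\end{equation}
In particular $W(1,e)\le C\,\exc(1,e)$. Since $1=\nu_N+|\nu-e|^2/2$, the divergence theorem also gives $\Hm^{N-1}(M_t\cap B_{7/8})\le C$ for these times. We claim that
\begin{equation}\label{tilt}
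\int_{-3/4}^0\int_{M_t\cap\{|x'|<3/4\}}|\nu'|^2\le C\de^2\,.
\end{equation}
We use the test field of Allard \cite{All86}. Let
\[
\tilde\Phi=\frac{\Psi_e+\Psi_{-e}}2\,,\qquad\xi=\frac{\nabla\Phi(e)-\nabla\Phi(-e)}2\,,\qquad b(\nu)=\tilde\Phi(\nu)\,\xi-(\xi\cdot\nu)\nabla\tilde\Phi(\nu)\,.
\]
Then $\tilde\Phi-\Phi$ is linear, $\nabla\tilde\Phi(\pm e)=\pm\xi$ and $\tilde\Phi(\pm e)=\xi_N>0$. Thus $b(\pm e)=0$ and, by convexity, $|\pa_N\tilde\Phi|\le\xi_N$. Since $\tilde\Phi(\nu)-|\xi\cdot\nu|=\min\{\Psi_e(\nu),\Psi_{-e}(\nu)\}$, we have
\begin{equation}\label{b}
|b(\nu)|\le C|\nu'|\,,\qquad b_N(\nu)\ge c|\nu'|^2\,,\qquad b(\nu)=-\xi_N\nabla^2\Phi(e)[\nu']+O(|\nu'||\nu-e|)\,.
\end{equation}
By \eqref{var space} with $\Gamma=\tilde\Phi$ and $Y=g\,\xi$,
\begin{equation}\label{b identity}
\int_{M_t}g\,H\,\xi\cdot\nu=\int_{M_t}\nabla g\cdot b(\nu)\,.
\end{equation}
From now on $\Gamma(\nu)=c_1\tilde\Phi(\nu)+c_2\nu_N$, where $c_1,c_2$ solve $\psi(\pm e)(\pm c_1\xi_N+c_2)=\pm\xi_N$. With this choice,
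\begin{equation}\label{Gamma}
\psi(\nu)\,\pa_N\Gamma(\nu)=\xi\cdot\nu+O(|\nu'|)\,,\qquad\Gamma(e)=\xi_N/\psi(e)\,.
\end{equation}
Let $\eta=\eta(x')\in C_c^\infty(D_{4/5})$ be equal to one on $D_{3/4}$. We integrate \eqref{var time}, with $g=x_N^2\eta^2$, over $(-3/4,0)$. By \eqref{energy} and $|x_N|\le\de$ we get $\iint x_N\eta^2H\,\psi\,\pa_N\Gamma=O(\de^2)$. Hence \eqref{b}, \eqref{Gamma} and \eqref{b identity} with $g=x_N\eta^2$ give
\[
c\iint\eta^2|\nu'|^2\le C\de^2+C\de\iint(1+|H|)\,|\eta|\,|\nu'|\,,
\]
and \eqref{tilt} follows from \eqref{energy} and Young's inequality.

\medskip\noindent{\it Step two}: Improvement of flatness. Consider a sequence of flows $M^k$ as in the statement, with $\de_k\to0$, with excesses tending to zero, and with converging coordinate frames. For $x'\in D_{3/4}$ and $t\in(-3/4,0)$ set
\[
h_k(x',t)=\frac1{\de_k}\int_{-\de_k}^{\de_k}1_{E^k_t}(x',x_N)\,dx_N-1\in[-1,1]\,.
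\]
For $\varphi\in C_c^\infty(D_{3/4})$ the divergence theorem gives
\begin{equation}\label{h}
\int_{M_t^k}\varphi\,x_N\nu_N=\de_k\int h_k\,\varphi\,,\qquad\int_{M_t^k}\varphi\,\nu'=\de_k\int h_k\nabla\varphi\,.
\end{equation}
By \eqref{tilt}, $h_k$ is bounded in $L^1((-3/4,0);BV(D_{3/4}))$. We apply \eqref{var time} with $g=x_N\varphi$, and then \eqref{Gamma}, \eqref{b identity}, \eqref{b} and \eqref{h}, to find
\[
\frac d{dt}\,\frac1{\de_k}\int_{M_t^k}x_N\,\varphi\,\Gamma(\nu)=\xi_N\int h_k\tr\big(\nabla^2\Phi(e)\nabla^2\varphi\big)+\mathrm{err}_k(t)\,,
\]
where
\[
|\mathrm{err}_k(t)|\le C(\varphi)\int_{M_t^k\cap\{|x'|<3/4\}}H^2+|H|+\big(|H|+|\nu-e|\big)\frac{|\nu'|}{\de_k}\,.
\]
By \eqref{energy} and \eqref{tilt}, $\mathrm{err}_k\to0$ in $L^1(-3/4,0)$. By \eqref{energy} and \eqref{h}, the quantity being differentiated is $\Gamma(e)\int h_k\varphi+o(1)$, uniformly in $t$. Thus $t\mapsto\int h_k\varphi$ is precompact in $L^1$ for every $\varphi$. Mollifying in $x'$ and using the $BV$ bound, we see that a subsequence of $h_k$ converges in $L^1$ to a function $f$. It satisfies $|f|\le1$ and
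\[
\pa_tf=\psi(e)\tr\big(\nabla^2\Phi(e)\nabla^2f\big)\qquad\text{in }D_{3/4}\times(-3/4,0)\,.
\]
Hence $f$ is smooth up to $t=0$, with uniform interior estimates.

A vertical segment which avoids $M_t^k\cap\{\nu_N\le0\}$ meets $M_t^k$ exactly once, at height $\de_kh_k$. By \eqref{energy}, the remaining segments lie over a subset of $D_{3/4}$ of vanishing measure. Moreover, the area of $M_t^k$ over a Borel set $G\subset D_{3/4}$ is at most $|G|+o(1)$. Consequently
\begin{equation}\label{L1 on M}
\int_{-3/4}^0\int_{M_t^k\cap\{|x'|<3/4\}}\Big|\frac{x_N}{\de_k}-f(x',t)\Big|\to0\,.
\end{equation}
This implies that $x_N/\de_k-f\to0$ uniformly on $M^k\cap(B_{1/2}\times[-1/4,0])$. Indeed, suppose that $x_N/\de_k-f\ge3\kappa$ at points $(x^k,t^k)$ of these sets, with $\kappa\in(0,1)$. Fix $r>0$ so small that $f$ oscillates by less than $\kappa$ on $B_r(x^k)\times(t^k-r^2,t^k]$. We rescale this cylinder to unit size and apply Lemma \ref{lemma contact}, with $\kappa/16$ in place of $\kappa$, to the function $(x_N-x_N^k)/(16\de_k)$. We find that $x_N/\de_k-f\ge\kappa$ on a subset of $M^k$ of measure at least $c\,r^{N+1}$, against \eqref{L1 on M}. The lower bound is proved in the same way.

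In particular $f(0,0)=0$, and $|f-\nabla f(0,0)\cdot x'|\le C_0\theta^2$ on $D_\theta\times(-\theta^2,0]$, with $C_0=C_0(N,\Phi,\psi)$. Fix $\theta<1/4$ with $C_0\theta\le1/4$. For large $k$, the flow $M^k$ is then $(e',\de_k/2)$-flat at scale $\theta$, where $e'$ is the direction of $(-\de_k\nabla f(0,0),1)$. By contradiction, this proves the existence of $e'$ when $\e_1$ is small.

\medskip\noindent{\it Step three}: Proof of \eqref{W step}. The second inequality holds because $\zeta=1$ on $B_\theta$. For the first one, let $\pi$ be the projection onto $e^\perp$ along $\xi$, and set
\[
w_r(t)=r^{1-N}\int_{M_t}\zeta(\pi x/r)\,\Psi_e(\nu)\,,\qquad r\in\{\theta,1\}\,.
\]
Replacing $\pi x$ by $x$, or $e$ by $e'$, changes these integrals by at most $C\de$. The radial function $\zeta-\theta^{1-N}\zeta(\cdot/\theta)$ has zero integral on $e^\perp$, so it is the divergence of some $Y\in C_c^\infty(D_{1/2};e^\perp)$. Testing \eqref{var space} for $\Psi_e$ with $Y\circ\pi$ gives
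\[
|w_1(t)-w_\theta(t)|\le C\int_{M_t\cap\{|x'|<3/4\}}(1+|H|)\,|\nu'|\,.
\]
By \eqref{energy} and \eqref{tilt}, the right-hand side is at most $C\de$ at some time $t_0\in(-1/4,-1/8)$. Since $\nabla\Psi_e(e)=0$ and $\nabla\Psi_e(-e)=-2\xi$, the function $g=\zeta(\pi x/\theta)$ satisfies $|\nabla g\cdot\nabla\Psi_e(\nu)|\le C|\nu'|$. Thus \eqref{var time}, \eqref{energy} and \eqref{tilt} give
\[
w_\theta(t)\le w_\theta(t_0)+C\de\le w_1(t_0)+C\de\qquad\forall t\in[t_0,0]\,,
\]
which completes the proof.
\end{proof}

\begin{lemma}\label{lemma one sheet}
There is $\e_0>0$ with the following property. If a smooth flow in $B_1\times(-1,0]$ is $(e,\e_0)$-flat at scale $1$ and $\exc(1,e)\le\e_0$, then in $B_{1/8}\times(-1/8,0]$ it is a graph in the direction $e$, with bounds on all derivatives depending only on $N$, $\Phi$ and $\psi$.
\end{lemma}

\begin{proof}
Fix a point $X$ of $M\cap(B_{1/2}\times(-1/4,0])$. We apply Lemma \ref{lemma step} with center $X$ at the scales $\theta^k/2$, $k\ge0$, obtaining directions $e_k$. The flatness at the $k$-th scale is $2^{2-k}\e_0$, which is summable. By \eqref{W step} and induction, $W$ and $\exc$ stay below $C\e_0$, with $C$ independent of $k$. If $\e_0$ is small the iteration therefore never stops. Since $M$ is smooth, $e_k\to\nu(X)$, and thus $|\nu(X)-e|\le C\e_0$.

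It follows that, over $D_{1/4}\times(-1/4,0]$, the flow is the graph of a function $f$ with $|\nabla f|\le1$. This function solves a uniformly parabolic equation $\pa_tf=a_{ij}(\nabla f)\pa_{ij}f$ with smooth coefficients. We conclude by the interior H\"older gradient estimate and by Schauder's theory \cite[Chapters IV and XII]{Lie}.
\end{proof}

The next two lemmas concern a single hypersurface. We identify the oriented line $\{w+\lambda v:\lambda\in\R\}$ with the pair $(v,w)$, where $|v|=1$ and $w\in v^\perp$. These pairs form a $(2N-2)$-dimensional submanifold of $\R^{2N}$. Counting intersections with lines to detect flatness is an idea used, for nonlocal perimeters, in \cite{CSV}.

\begin{lemma}\label{lemma lines}
Let $M$ be a smooth, oriented, properly embedded hypersurface in $B_1$.
\begin{itemize}
\item[(i)] The set $\mathcal T$ of the lines tangent to $M$ at some point satisfies
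\[
\Hm^{2N-3}(\mathcal T)+\int_{\Sph^{N-1}}\Hm^{N-2}\big(\{w:(v,w)\in\mathcal T\}\big)\,dv\le C\int_M|A|\,.
\]
\item[(ii)] Let $\pi$ be the orthogonal projection onto a subspace, let $v$ be a unit vector with $\pi v=0$, and let $f\in C_c^1(B_1\times\Sph^{N-1})$ be supported in $\{\nu\cdot v\neq0\}$. Then the push-forward by $\pi$ of $f(x,\nu)\,\Hm^{N-1}\llcorner M$ has a density whose $BV$ norm is at most $C(f,v)\int_M(1+|A|)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The set $\mathcal T$ is the image of the unit tangent bundle of $M$ under the map $(x,v)\mapsto(v,x-(x\cdot v)v)$. The derivatives of this map along the fibers are bounded. If $x$ moves in a tangent direction $\tau$ and $v$ is parallel transported, the derivative is
\[
\big(0,\tau-(\tau\cdot v)v\big)+(A[\tau]\cdot v)\,\Xi\,,\qquad\Xi=\big(-\nu,(x\cdot\nu)v+(x\cdot v)\nu\big)\,.
\]
For $\tau=v$ this is $(A[v]\cdot v)\,\Xi$. The other multiples of $\Xi$ therefore do not contribute to the Jacobian, which is at most $C|A|$. The first bound follows from the area formula, and the second one from Eilenberg's inequality for the map $(v,w)\mapsto v$.

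(ii) The density exists because $\pi|_M$ is a submersion where $\nu\cdot v\ne0$. If $e$ is a unit vector in the range of $\pi$, then $Y=e-(e\cdot\nu)v/(v\cdot\nu)$ is tangent to $M$ and $\pi Y=e$. Hence, for every test function $\varphi$,
\[
\Big|\int_Mf\,(\pa_e\varphi)\circ\pi\Big|=\Big|\int_M(\varphi\circ\pi)\Div_M(fY)\Big|\le C\sup|\varphi|\int_M(1+|A|)\,.\qedhere
\]
\end{proof}

The following lemma corresponds to the compactness argument of \cite{DPM} for minimizers with small curvature. Crossing hyperplanes are now excluded by embeddedness. The first part of the proof is borrowed from the theory of curvature varifolds \cite{Hut}.

\begin{lemma}\label{lemma plane}
Let $M_k$ be smooth, oriented, properly embedded hypersurfaces in $B_1$, with uniformly bounded areas and with $\int_{M_k}|A|+(x\cdot\nu)^2\to0$. Then a subsequence of $\Hm^{N-1}\llcorner M_k$ converges to a measure supported in a hyperplane through the origin.
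\end{lemma}

\begin{proof}
Up to a subsequence, the push-forwards of $\Hm^{N-1}\llcorner M_k$ by $x\mapsto(x,\nu(x))$ converge to a measure $\mathcal V$ on $B_1\times\Sph^{N-1}$, concentrated on $\{x\cdot\nu=0\}$. The divergence theorem for the tangent fields $\varphi(x,\nu)(e-(e\cdot\nu)\nu)$ gives, in the limit,
\[
\int\nabla_x\varphi\cdot\big(e-(e\cdot\nu)\nu\big)\,d\mathcal V=0\qquad\forall e\in\R^N\,,\ \varphi\in C_c^1(B_1\times\Sph^{N-1})\,.
\]
Disintegrating with respect to $\nu$, we find a measure $\omega$ on $\Sph^{N-1}$ such that
\begin{equation}\label{planes}
\int\varphi\,d\mathcal V=\int_{\Sph^{N-1}}\Big(\int_{\nu^\perp\cap B_1}\varphi(x,\nu)\,d\Hm^{N-1}(x)\Big)\,d\omega(\nu)\,.
\end{equation}
Suppose that $\spt\omega$ contains linearly independent vectors $\nu_1,\nu_2$. Let $\Pi$ be their span, and let $\pi$ be the projection onto $\Pi^\perp$. Given a small $\eta>0$, let $f_i\ge0$ be smooth, supported in $\{|x|<\eta,\,|\nu-\nu_i|<\eta\}$, and positive at $(0,\nu_i)$. By Lemma \ref{lemma lines}(ii) with $v=\nu_i$, the densities $g_i^k$ of $\pi_\#(f_i\,\Hm^{N-1}\llcorner M_k)$ converge in $L^1(\Pi^\perp)$. By \eqref{planes}, both limits are positive near the origin. Thus the measure of $\{g_1^k>0\}\cap\{g_2^k>0\}$ is bounded from below.

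By the coarea formula and Sard's theorem, for large $k$ this set contains a point $w$ such that $M_k\cap(w+\Pi)$ is a properly embedded one-dimensional manifold which meets both $\{f_1>0\}$ and $\{f_2>0\}$, and on which $\int|A|\,d\Hm^1<\eta$. Hence this manifold has, for $i=1,2$, a component which meets $B_\eta$ and along which $|\nu-\nu_i|<2\eta$. The tangent of this component stays $C\eta$-close to the line $\Pi\cap\nu_i^\perp$, so it crosses the disc $B_{1/2}\cap(w+\Pi)$. If $\eta$ is small, the two components must intersect. At an intersection point $\nu$ is $2\eta$-close to both $\nu_1$ and $\nu_2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop criterion}]
We translate $X$ to the origin. Constants may now depend on \eqref{approx} and on $\mu$. Radii are small and, unless they are being differentiated, of the form $2^{-i}$. The words ``for large $j$'' allow the threshold to depend on the radii involved. We write $M_{j,t}^{s'}$ for the time slices of $M_j^{s'}$.

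\medskip\noindent{\it Step one}: Area and curvature bounds. Set
\[
\mathbf m_j(r)=\frac{\sigma_j(Q_r)}{r^{N+1}}\,,\qquad
\mathbf k_j(r)=\frac1{r^N}\int_{Q_r}|A|\,d\sigma_j\,,\qquad
\mathbf d_j(r)=\frac1{r^{N+3}}\int_{B_{r/2}\times(-\frac{r^2}2,-\frac{r^2}4)}(x\cdot\nu)^2\,d\sigma_j\,.
\]
We claim that, along a subsequence, for every $r$ and for large $j$,
\begin{equation}\label{bounds}
\mu_j(Q_r)\le Cr^{N-1+\gamma}\,,\qquad\mathbf m_j(r)\le C\,,\qquad\mathbf k_j(r)\le Cr^{\gamma/4}\,,
\end{equation}
and that
\begin{equation}\label{conical}
\lim_{r\to0}\,\lim_{j\to\infty}\mathbf d_j(r)=0\,.
\end{equation}
The first bound follows from \eqref{good point}. Since $r|A|\le r^{\gamma/4}+r^{-\gamma/4}(r|A|)^p$ and $p=2-\gamma/2$, it implies
\begin{equation}\label{young}
\mathbf k_j(r)\le Cr^{\gamma/4}\big(1+\mathbf m_j(r)\big)\,.
\end{equation}
Let $\chi(x)=(1-|x|^2/4)_+^2$, and for a smooth flow let $I(r,t)=r^{1-N}\int_{M_t}\chi(x/r)\Phi(\nu)$. A direct computation gives
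\[
r\,\pa_rI=r^{-N-1}\int_{M_t}\sqrt{\chi(x/r)}\,(x\cdot\nu)^2\,\Phi(\nu)-r^{1-N}\int_{M_t}\Phi(\nu)\Div_M\big(\chi(x/r)\,x\big)\,.
\]
By the divergence theorem, the last term is bounded by $Cr^{2-N}\int_{M_t\cap B_{2r}}|A|$ in absolute value. By \eqref{var time}, $\pa_tI\le Cr^{-N}\int_{M_t\cap B_{2r}}|A|$. We sum these inequalities over the levels with the weights in \eqref{def mu}. If $\Theta_j(r)$ is the corresponding sum of the averages of $I(r,\cdot)$ over $(-2r^2,-r^2)$, we obtain
\begin{equation}\label{almost monotone}
\Theta_j(r/2)+c\,\mathbf d_j(r)\le\Theta_j(r)+C\,\mathbf k_j(2r)\,,\qquad\mathbf m_j(r)\le C\,\Theta_j(r)+C\,\mathbf k_j(2r)\,.
\end{equation}
We pass to a subsequence along which these countably many quantities converge, and drop the index $j$ for the limits. By \eqref{young} and \eqref{almost monotone},
\[
\mathbf m(r)\le C+C\sum_{\rho>r}\rho^{\gamma/4}\big(1+\mathbf m(\rho)\big)\,.
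\]
The discrete Gronwall lemma shows that $\mathbf m$ is bounded, and \eqref{bounds} follows. Then \eqref{almost monotone} gives $\sum_r\mathbf d(r)<\infty$, which proves \eqref{conical}.

By the definition of $\sigma_j$ and the coarea formula, \eqref{bounds} also implies that, for large $j$ and all $\tau\in(0,1)$,
\begin{align}
\int_{s-\tau}^{s+\tau}\Big(\iint_{M_j^{s'}\cap Q_r}|A|\Big)\,ds'&\le C\,\tau^{1-\beta}\,r^{N+\gamma/4}\,,\label{near A}\\
\int_{Q_r\cap\{|U_j-s|<\tau\}}|H|\,dx\,dt&\le C\,\tau^{1-\beta}\,r^{N-1+\gamma}\,.\label{near H}
\end{align}

\medskip\noindent{\it Step two}: We show that there are unit vectors $e_r$ and numbers $\de_r\to0$ such that, for large $j$,
\begin{equation}\label{flat}
M_j^s\cap Q_r\subset\{|x\cdot e_r|<\de_r\,r\}\,.
\end{equation}
Since $u-s$ takes both signs near each of its zeros, $M_j^s$ converges to $\{u=s\}$ locally in the Hausdorff sense. It thus suffices to prove that, for every sequence $r_k\to0$, the parabolic rescalings of $\{u=s\}$ by $1/r_k$ have a subsequence which accumulates in $Q_2$ only on $P\times\R$, for some hyperplane $P\ni0$. If $j_k\to\infty$ fast enough, we may replace these sets by the rescalings $M^k$ of $M_{j_k}^s$.

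By \eqref{bounds} and \eqref{conical} at the scales $8r_k$, there are times $t_k\in(-32,-16)$ at which the hypersurfaces $M^k_{t_k}$ satisfy the assumptions of Lemma \ref{lemma plane} in $B_4$. Let $P$ be the resulting hyperplane, and let $g\in C_c^1(B_4\setminus P)$ be nonnegative. Then $\int_{M^k_{t_k}}g\,\Phi(\nu)\to0$. By \eqref{var time} and \eqref{bounds}, $\int_{M^k_t}g\,\Phi(\nu)\to0$ uniformly for $t\in(-16,16)$. By Lemma \ref{lemma contact} with $\ell=0$, no point of $Q_2\setminus(P\times\R)$ is an accumulation point of the sets $M^k$. This proves \eqref{flat}.

\medskip\noindent{\it Step three}: We define the height of the ridges between sheets. We may assume $\de_r<1/16$ and $e_r\cdot e_{r/2}\ge0$. Let
\[
\Li_r=\big\{(v,w):v\cdot e_r>1/2\,,\ |w|<r/8\big\}\,,
\]
endowed with the measure $dv\,dw$. Up to a rotation and a dilation in $w$, this is a fixed connected Lipschitz domain in the manifold of lines. Moreover, $\Li_r\cap\Li_{r/2}$ occupies a definite fraction of both $\Li_r$ and $\Li_{r/2}$. For $L=(v,w)\in\Li_r$ and $|t|<r^2$ consider
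\[
\phi(\lambda)=U_j(w+\lambda v,t)-s\,,\qquad|\lambda|\le r/2\,.
\]
By \eqref{flat}, the zeros of $\phi$ lie in an interval of length at most $4\de_rr$, and satisfy
\begin{equation}\label{zeros}
|\lambda|\le2|w|+2\de_rr<3r/8\,.
\end{equation}
Hence the signs $\iota_\pm$ of $\phi(\pm r/2)$ do not depend on $(L,t)$. Let $n_r(L,t)$ be the number of zeros of $\phi$, and let
\[
Z_r(L,t)=\max_{-r/2\le\lambda_1\le\lambda_2\le r/2}\Big(\min\big\{-\iota_-\,\phi(\lambda_1)\,,\,-\iota_+\,\phi(\lambda_2)\big\}\Big)_+\,.
\]
We omit the dependence on $j$. If the minimum is positive, then $\lambda_1$ and $\lambda_2$ lie between the first and the last zero of $\phi$. The function $Z_r$ has the following properties.
\begin{itemize}
\item[(a)] It is Lipschitz, with $Z_r\le Cr$ and $|\pa_tZ_r|\le C$. This follows from \eqref{approx}.
\item[(b)] $Z_r=Z_{r/2}$ on $\Li_r\cap\Li_{r/2}$ for $|t|<r^2/4$. Indeed, by \eqref{zeros}, on such lines $\phi$ has no zeros with $r/4\le|\lambda|\le r/2$.
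\item[(c)] If $Z_r(L,t)=\tau'>0$, then $L$ is tangent to $M_{j,t}^{s+\tau'}$ or to $M_{j,t}^{s-\tau'}$ in $B_r$. If $\iota_+=\iota_-$, this holds because $\tau'$ is an interior maximum of $-\iota_+\phi$. Otherwise an optimal pair has $\lambda_1<\lambda_2$, and if neither of $\pm\tau'$ were a critical value of $\phi$, we could increase the minimum by moving $\lambda_1$ and $\lambda_2$.
\item[(d)] If $n_r\ge2$ and all zeros are simple, then $|\phi|\le Z_r$ between some pair of consecutive zeros. If $\iota_+=\iota_-$, this holds between the first two zeros. Otherwise $n_r\ge3$, and $\phi$ has sign $-\iota_-$ between the first two zeros and sign $-\iota_+$ between the second and the third. One of these two intervals has the required property.
\end{itemize}

\medskip\noindent{\it Step four}: High ridges are rare. Fix $r$ and let $\tau=r^{2-\gamma/2}$, so that $\tau^{-\beta}\le r^{-\gamma/8}$. We claim that, for large $j$,
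\begin{equation}\label{high}
\avg_{\Li_r}1_{\{Z_r(\cdot,t)\ge\tau\}}\le Cr^{\gamma/8}\qquad\forall\,|t|<r^2\,.
\end{equation}
For $\rho\le r$ let $\tilde Z_\rho=\min\{Z_\rho,\tau\}$ and $z_\rho(t)=\avg_{\Li_\rho}\tilde Z_\rho(\cdot,t)$. By the Poincar\'e inequality on $\Li_\rho$, the coarea formula, (c) and Lemma \ref{lemma lines}(i),
\[
\avg_{\Li_\rho}\big|\tilde Z_\rho(\cdot,t)-z_\rho(t)\big|\le C\rho^{2-N}\int_{s-\tau}^{s+\tau}\Big(\int_{M_{j,t}^{s'}\cap B_\rho}|A|\Big)\,ds'\,.
\]
We average over $|t|<\rho^2$. By \eqref{near A} and by the bound on $\pa_tZ_\rho$ in (a), for large $j$,
\[
\avg_{\Li_\rho}\big|\tilde Z_\rho(\cdot,0)-z_\rho(0)\big|\le C\big(\tau^{1-\beta}\rho^{\gamma/4}+\rho^2\big)\,.
\]
By (b), the same bound holds for $|z_\rho(0)-z_{\rho/2}(0)|$. We sum over the finitely many radii between $r^2$ and $r$. Since $z_{r^2}(0)\le Cr^2$ by (a), we obtain
\[
z_r(t)\le z_r(0)+Cr^2\le C\big(\tau^{1-\beta}r^{\gamma/4}+r^2\big)\le C\,\tau\,r^{\gamma/8}\,,
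\]
and \eqref{high} follows.

\medskip\noindent{\it Step five}: Low ridges are rare. Fix $|t|<r^2$, a direction $v$ with $v\cdot e_r>1/2$, and $\tau'\in(\tau,2\tau)$. Let $\Delta=v^\perp\cap B_{r/8}$. Let $T$ be the relatively closed set of those $w\in\Delta$ for which one of $0,\tau',-\tau'$ is a critical value of $\phi$. By Lemma \ref{lemma lines}(i), \eqref{bounds} and \eqref{near A},
\begin{equation}\label{T}
\avg_{t,\,v,\,\tau'}\Hm^{N-2}(T)\le C\,\tau^{-\beta}\,r^{N-2+\gamma/4}\le Cr^{N-2}\,.
\end{equation}
Assume that $\Hm^{N-2}(T)<\infty$. Let $\Omega^\pm\subset B_r$ be the union, over $w\in\Delta\setminus T$, of the open segments between consecutive zeros of $\phi$ on which $0<\pm\phi<\tau'$. Over $\Delta\setminus T$ the zeros of $\phi$ are simple and vary smoothly, and the maximum of $|\phi|$ between two consecutive zeros is continuous and never equal to $\tau'$. Hence $\Omega^\pm$ is open. Its boundary consists of a part $S^\pm\subset M^s_{j,t}$ over $\Delta\setminus T$, with outer normal $\mp\nu$, and of a part over $T\cup\pa\Delta$. By \eqref{flat}, the latter has measure at most $C\de_rr\,(\Hm^{N-2}(T)+r^{N-2})$.

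We apply the divergence theorem in $\Omega^\pm$ to the bounded field $\nabla\Phi(\nabla U_j)$, whose divergence is $H$. This gives
\[
\int_{S^\pm}\Phi(\nu)\le\int_{B_r\cap\{|U_j(\cdot,t)-s|<2\tau\}}|H|\,dx+C\de_r\,r\,\big(\Hm^{N-2}(T)+r^{N-2}\big)\,.
\]
By (d), the projection of $S^+\cup S^-$ on $v^\perp$ contains every $w\in\Delta\setminus T$ for which $n_r\ge2$ and $Z_r<\tau$. Averaging over $t$, $v$ and $\tau'$, and using \eqref{near H} and \eqref{T}, we find
\[
\avg_{\Li_r\times(-r^2,r^2)}1_{\{n_r\ge2,\ Z_r<\tau\}}\le C\big(\tau^{1-\beta}r^{\gamma-2}+\de_r\big)\le C\big(r^{3\gamma/8}+\de_r\big)\,.
\]
Together with \eqref{high}, this shows that, for large $j$,
\begin{equation}\label{one crossing}
\avg_{\Li_r\times(-r^2,r^2)}1_{\{n_r\ge2\}}\le C\big(r^{\gamma/8}+\de_r\big)\,.
\end{equation}

\medskip\noindent{\it Step six}: Conclusion. Let $r_k=2^{-k}$. Choose $J_k$ so that, for $j\ge J_k$, the estimates \eqref{bounds}, \eqref{flat} and \eqref{one crossing} hold at scale $r_k$, and $M_j^s$ meets $Q_{r_k/k}$. Take arbitrary indices $j_k\ge J_k$, and let $M^k$ be the rescaling of $M_{j_k}^s$ by $1/r_k$. We write $e=e_{r_k}$.

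By \eqref{bounds} and \eqref{one crossing}, we can choose $t_k\in(-1,-1/2)$ and $v_k$ with $v_k\cdot e>1/2$ so that the following holds. The hypersurfaces $S_k=M^k_{t_k}\cap B_1$ have bounded areas, $\int_{S_k}|A|\to0$, and the set $G_k$ of those $w\in v_k^\perp\cap B_{1/8}$ whose segment meets $S_k$ at least twice has vanishing measure. By \eqref{flat} and the divergence theorem for the field $\eta\,(x\cdot e)\,e$, with $\eta$ a cut-off function,
\begin{equation}\label{unoriented}
\int_{S_k\cap B_{1/2}}1-(\nu\cdot e)^2\to0\,.
\end{equation}
In particular, the part of $S_k\cap B_{1/2}$ where $|\nu\cdot v_k|<1/4$ has vanishing area. We apply Lemma \ref{lemma lines}(ii) to the projection along $v_k$, with $f$ a fixed nonnegative function of $|x|$ and $\nu\cdot v_k$ which equals one for $|x|\le1/10$ and $|\nu\cdot v_k|\ge1/4$. The resulting densities are bounded in $BV$, and hence equi-integrable. Thus the part of $S_k\cap B_{1/10}$ over $G_k$ also has vanishing area. Every other point of $S_k\cap B_{1/10}$ is the only zero on its segment, and is simple. Such points exist only if $\iota_+=-\iota_-$, and at them $\nu\cdot v_k$ has the sign $\iota_+$.

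If $\iota_+=\iota_-$ for infinitely many $k$, then $\Hm^{N-1}(S_k\cap B_{1/10})\to0$ along these indices. By \eqref{var time} and \eqref{bounds}, $\Hm^{N-1}(M^k_t\cap B_{1/20})\to0$ uniformly for $|t|<1/2$. As $M^k$ contains points tending to the origin, this contradicts Lemma \ref{lemma contact}. Hence $\iota_+=-\iota_-$ for large $k$, and \eqref{unoriented} gives $\int_{S_k\cap B_{1/10}}|\nu-\iota_+e|^2\to0$. Using \eqref{var time} for $\Psi_{\iota_+e}$, and \eqref{bounds} once more, we get
\[
\sup_{|t|<1/2}\int_{M_t^k\cap B_{1/20}}|\nu-\iota_+e|^2\to0\,.
\]
Moreover, $U_{j_k}-s$ has the sign of $\iota_+\,x\cdot e$ outside the slab in \eqref{flat}. Therefore, for large $k$, the flow $M^k$ satisfies the rescaled assumptions of Lemma \ref{lemma one sheet} in the backward cylinder of radius $\rho=1/20$ and final time $\rho^2/16$.

Since the indices $j_k\ge J_k$ were arbitrary, there is one value of $k$ for which this is true for all $j\ge J_k$. By Lemma \ref{lemma one sheet}, in a fixed neighborhood of $X$ the flows $M_j^s$ are then graphs with uniform bounds on all derivatives. They converge smoothly to a smooth flow, which coincides with $\{u=s\}$ by Hausdorff convergence. On its inner side $u\le s$ and $u\ne s$, so that $u<s$. In the same way $u>s$ on its outer side. Thus $X$ is regular.
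\end{proof}

\appendix

\section{Variation formulas and regularization of the level set equation}

The two lemmas below are essentially known. We give short proofs because we use them for integrands which need not be even, and in the first case not even positive.

\begin{lemma}\label{lemma variations}
Every smooth flow satisfies \eqref{var space} and \eqref{var time}.
\end{lemma}

\begin{proof}
We have $\Div_M(\nabla\Gamma(\nu))=c_1H$ and $\nabla\Gamma(\nu)\cdot\nu=\Gamma(\nu)$. The field $\Gamma(\nu)Y-(Y\cdot\nu)\nabla\Gamma(\nu)$ is therefore tangent to $M_t$. By the symmetry of $A$, its tangential divergence is
\[
\Gamma(\nu)\Div Y-\nu\cdot\nabla Y[\nabla\Gamma(\nu)]-c_1H\,Y\cdot\nu\,,
\]
which proves \eqref{var space}. Along the normal motion $\pa_t\nu=-\nabla^MV$, and the area element changes at the rate $V\tr A$. Thus
\[
\frac d{dt}\int_{M_t}g\,\Gamma(\nu)=\int_{M_t}V\,\Gamma(\nu)\,(\nabla g\cdot\nu+g\tr A)-g\,\big(\nabla\Gamma(\nu)-\Gamma(\nu)\nu\big)\cdot\nabla^MV\,.
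\]
Integrating the last term by parts gives $\int_{M_t}V(c_1gH+\nabla g\cdot\nabla\Gamma(\nu))$, which is \eqref{var time}.
\end{proof}

The next construction is the regularization of Evans and Spruck \cite{ES1}, adapted to \eqref{lse}.

\begin{lemma}\label{lemma regularization}
Let $u_0$ and $u$ be as in Theorem \ref{thm main}, and let $N=n+1$. There are extensions of $\Phi,\psi$ to $\R^N$ as in Definition \ref{def flow} with the following property. Take a cube containing a ball $B\supset\spt\nabla u_0$ in its interior, and extend $u_0$ and $u$ periodically from this cube. Then for $\e\in(0,1)$ there is a smooth periodic function $u_\e$ on $\R^n\times[0,\infty)$, with datum $u_0$, such that $u_\e-\e x_N$ solves \eqref{lse} in $\R^N$. Moreover, $|\nabla u_\e|+|\pa_tu_\e|\le C$, and $u_\e\to u$ locally uniformly as $\e\to0$.
\end{lemma}

\begin{proof}
Write the vectors of $\R^N$ as $(q,y)\in\R^n\times\R$. Choose $c>0$ with $2c|q|\le\Phi(q)$, and set
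\[
\Phi_1=\sqrt{\Phi(q)^2+y^2}\,,\qquad\Phi_2=\sqrt{c^2|q|^2+4y^2}\,,\qquad m(a,b)=\int\max\{\lambda a,b\}\,\varrho(\lambda)\,d\lambda\,,
\]
where $\varrho\in C_c^\infty((2/3,3/2))$ is a probability density with mean one. For $a,b>0$ the function $m$ is smooth, convex, one-homogeneous and nondecreasing in each variable. The function $m(\Phi_1,\Phi_2)$ equals $\Phi$ on $\{y=0\}$, and equals $\Phi_2$ near $\{q=0,\,y\neq0\}$. It is therefore smooth away from the origin. It is elliptic because its Hessian is at least $\pa_am\,\nabla^2\Phi_1+\pa_bm\,\nabla^2\Phi_2$. This is our extension of $\Phi$, and the same formula extends $\psi$.

The function $u_\e-\e x_N$ solves \eqref{lse} if and only if
\[
\pa_tu_\e=\sum_{i,k=1}^n(\psi\,\pa_{ik}\Phi)(\nabla u_\e,-\e)\,\pa_{ik}u_\e\,.
\]
The coefficients are smooth and bounded independently of $\e$. They form a positive definite matrix, because $(\nabla u_\e,-\e)\notin\R^n\times\{0\}$. The maximum principle for the differentiated equation gives the a priori bounds $|\nabla u_\e|\le\sup|\nabla u_0|$ and $|\pa_tu_\e|\le C\sup|\nabla^2u_0|$. For fixed $\e$ the equation is then uniformly parabolic, and it has a smooth periodic solution for all times \cite[Chapter XII]{Lie}.

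Any limit of $u_\e$ satisfies the viscosity inequalities for \eqref{lse} at the points where the test function has nonzero spatial gradient, and at those where its spatial gradient and Hessian both vanish. These test functions suffice \cite[Section 2.2]{Gig}, so the limit is a viscosity solution. The periodic extension of $u$ is also a solution, since $u$ is constant outside $B$. By uniqueness the two coincide.
\end{proof}

\begin{remark}
The periodic extension does not change $u$ in $B$, which is the only region used in the proof of Theorem \ref{thm main}. To obtain Proposition \ref{prop estimate} on the whole of $\R^N$, one takes cubes $K_j$ invading $\R^n$, and then $\e_j\le|K_j|^{-1}$ so small that $|u_{\e_j}-u|\le1/j$ on $K_j\times[0,j]$. The estimates in that proof are uniform in $j$: besides the Lipschitz bounds, they involve only the integrals of $F$, $G(\nabla U)$ and $|H|$ at time zero, and outside $B$ these integrands are $O(\e_j)$, $O(\e_j)$ and $0$.
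\end{remark}

\end{document}
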